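\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{hyp}{Hypothesis H}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{rmk}{Remark}[introthm]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sP}{\mathsf P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\dtv}{d_{G_k}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\title{Cutoff for Almost All Random Walks on Finite Groups,\\
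Down to the Generation Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G_k$ be the Cayley graph of a finite group $G$ with $k$ independent uniform
generators, and let $d(G)$ be the least number of elements that generate $G$.
Hermon and Olesker-Taylor proved cutoff for the random walk on $G_k$ when $G$ is
Abelian and $k-d(G)\gg1$. Zhu recently proved it for every group when
$k\ge2^{14}\log|G|$.

We prove cutoff for \emph{every} finite group when $k\asymp\log|G|$ and
$k-d(G)\gg1$, with an explicit cutoff time if $k-d(G)\ll k$. This range is
optimal: once $k\ll\log|G|$, the condition $k-d(G)\gg1$ no longer ensures that
$G_k$ is connected. If $k-d(G)\ge\log k$, then cutoff persists down to
$k\gg\log|G|/\log\log\log|G|$.

We also prove Wilson's conjecture, that $\Z_2^m$ mixes most slowly among all
groups of order at most $2^m$. Finally, we sharpen the Alon--Roichman theorem:
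for any $\eps>0$ and any finite group, $d(G)+\eps\log|G|$ random elements give
an expander with high probability.
\end{abstract}

\begin{quote}\small
\emph{Keywords:} cutoff, mixing times, random Cayley graphs, expanders, entropy

\emph{MSC 2020 subject classifications:} 05C48, 05C81; 20P05; 60B15, 60J27
\end{quote}

\section{Introduction and Statement of Results}

\subsection{Motivation, Brief Overview of Results and Notation}

\subsubsection{Motivating Conjectures}

Two conjectures have guided the study of walks with random generators. Aldous and
Diaconis \cite{AD} predicted cutoff on $G_k$ for every group $G$ when
$k\gg\log|G|$ and $\log k\ll\log|G|$. Wilson \cite[Conjecture~7]{W} predicted
that no group of order at most $2^m$ mixes more slowly than $\Z_2^m$.

Hermon and Olesker-Taylor \cite[Theorem~A]{HOT} showed that, for Abelian groups,
cutoff needs little more than enough elements to generate the group: the
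condition $k-d(G)\gg1$ suffices. They also proved Wilson's conjecture for
nilpotent groups. Zhu \cite{Zhu} has now proved the Aldous--Diaconis conjecture,
in the range $k\ge2^{14}\log|G|$. There the graph is a strong expander, and the
walk mixes before it has used most of its generators. For smaller $k$, both of
these properties can fail.

\subsubsection{Brief Overview of Results}

We determine how far the theorem of Hermon and Olesker-Taylor extends to
arbitrary groups. It extends, with the same hypothesis, exactly as far as
$k\gtrsim\log|G|$. With a slightly stronger hypothesis it extends below that
order. The main step is to classify the representations in which the walk relaxes
slowly: all of them come from cocycles with values in small modules. An entropy
inequality then turns cutoff into a proof of Wilson's conjecture.

\subsubsection{Notation and Terminology}

Statements refer implicitly to sequences of groups with $n:=|G|\to\infty$, and
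\emph{whp} means with probability tending to $1$. We write $\ll$, $\lesssim$ and
$\asymp$ for smaller, at most equal, and equal order. Let $Z_1,\dots,Z_k$ be
independent and uniform on $G$, and abbreviate $d:=d(G)$.

Each index $i\in[k]$ has an independent Poisson clock of rate $1/k$. The walk $S$
starts at the identity. When clock $i$ rings, $S$ is multiplied on the right by
$Z_i$ (the \emph{directed} walk), or by $Z_i^{\pm1}$ with a fair sign (the
\emph{undirected} walk). All results hold for both walks. A subscript $Z$ denotes
conditioning on the generators. Put $p_t(g):=\PP_Z(S(t)=g)$, and let $\dtv(t)$ be
the total variation (TV) distance from $p_t$ to the uniform law. There is
\emph{cutoff whp at time $\tau$}, a deterministic sequence, if
$\dtv((1-\eps)\tau)\to1$ and $\dtv((1+\eps)\tau)\to0$ in probability for every
$\eps\in(0,1)$.

\subsection{Statements of Main Results}

\subsubsection{Cutoff for All Finite Groups}

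A \emph{module} is a finite Abelian group $V$ on which $G$ acts by automorphisms;
isomorphic modules are identified. Let $\cD(V)$ be its group of \emph{cocycles},
the maps $f:G\to V$ with $f(gh)=f(g)+gf(h)$. A \emph{pair} $(V,\chi)$ is a
non-zero module together with a character $\chi$ of $V$ whose kernel contains no
non-zero submodule.

\begin{defn}
Put $M:=\max\{1,k^{-1}\log n\}$ and $B:=\lceil4e^{4M}\rceil$. For a module $V$
and a pair $(V,\chi)$, set
\[
\Delta(V):=\log\frac{|V|^k}{|\cD(V)|},\qquad
\varphi(v):=\frac1n\sum_{g\in G}\chi(gv),\qquad
\lambda(V,\chi):=\min_{v\ne0}\bigl(1-\Re\varphi(v)\bigr).
\]
For $k>d$, let $\sigma$ be the maximum of $0$ and of
$\frac1{2\lambda(V,\chi)}\log\frac k{\Delta(V)}$ over all pairs with $|V|\le B$.
\end{defn}

\begin{introthm}\label{thm:A}
Let $G$ be any finite group and let $k\lesssim\log|G|$. Suppose that either
\begin{enumerate}
\item[(i)] $k\asymp\log|G|$ and $k-d(G)\gg1$, or
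\item[(ii)] $k\gg\log|G|/\log\log\log|G|$ and $k-d(G)\ge\log k$.
\end{enumerate}
Then the walk on $G_k$ has cutoff whp. In case \textup{(i)}, if $k-d(G)\ll k$,
the cutoff time is $\sigma k$.
\end{introthm}

\begin{rmk}
Together with Zhu's theorem, this gives cutoff for every group whenever
$k\gtrsim\log|G|$, $\log k\ll\log|G|$ and $k-d(G)\gg1$. Since
$d(G)\le\log_2|G|$, the lower bounds on $k$ hold if $k-\log_2|G|\gg1$. No weaker
condition in terms of $|G|$ alone is possible: $\Z_2^m$ is not generated whp
unless $k-m\gg1$.
\end{rmk}

\begin{rmk}
The range in (i) is optimal. However slowly $k/\log|G|$ is required to vanish,
there are examples with $k-d(G)\gg1$ in which $G_k$ is disconnected whp; see
Proposition~\ref{prop:sharp}. We do not settle whether connectivity whp implies
cutoff for all diverging $k\ll\log|G|$; see \S\ref{sec:open}.
\end{rmk}

\subsubsection{Wilson's Conjecture}

Let $H_2(s)$ be the entropy at time $s$ of the rate-$1$ walk on $\Z_2$, that is,
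the binary entropy of $\frac12(1+e^{-2s})$. For $k>\log_2n$, define $T(k,n)$ by
$kH_2(T(k,n)/k)=\log n$.

\begin{introthm}\label{thm:B}
Let $G$ be any group of order $n$. If $k-\log_2n\gg1$ and $\log k\ll\log n$, then
$\dtv((1+\eps)T(k,n))\to0$ in probability, for every $\eps>0$.
\end{introthm}

\begin{rmk}
Under these conditions the walk on $\Z_2^m$ with $m=\lceil\log_2n\rceil$ has
cutoff at $T(k,2^m)\ge T(k,n)$; see \cite[Theorem~1]{W} and
\cite[Theorem~A and \S1.3.1]{HOT}. For larger $m$ the walk projects onto this
one. So Theorem~\ref{thm:B} is Wilson's conjecture, as formulated in
\cite[\S1.1.1]{HOT}. Zhu \cite{Zhu} announces a proof as work in preparation; we
have not seen that proof.
\end{rmk}

\subsubsection{Expander Graphs of All Finite Groups}

Let $\gamma$ be the spectral gap of the undirected walk on $G_k$.

\begin{introthm}\label{thm:C}
For every $\eps>0$ there is a $c>0$ such that, for any finite group $G$, if
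$k\ge d(G)+\eps\log|G|$ then $\gamma\ge c$ whp.
\end{introthm}

Both terms are needed, as $\Z_2^m$ and the cyclic groups show.

\subsection{Historic Overview}

\subsubsection{Cutoff}

For $k\gg\log n$, Dou and Hildebrand \cite{DH} and Roichman \cite{R} gave an
upper bound on mixing that is valid for all groups. For $k\lesssim\log n$, cutoff
was known for Abelian groups and some nilpotent ones \cite{W,HOT,HH}, and for
dihedral groups of order twice a prime \cite{HR}. Recent work characterises
cutoff for arbitrary sparse generating sets of Abelian \cite{BHS} and nilpotent
\cite{HHS} groups. To our knowledge, the best result for arbitrary groups is
\cite[Theorem~1.2]{Zhu}: there is cutoff whp if $k\ge2^{14}\log n$ and
$\log k\ll\log n$.

Section~\ref{sec:far} uses two earlier ideas. The passage from concentration of
information to cutoff is due to Salez \cite{Sal}. The change of coordinates in
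Proposition~\ref{prop:var} is due to Zhu \cite{Zhu}, who applies it to walks of
at most $k/4096$ steps. We need it for times much larger than $k$, so we give a
full proof.

\subsubsection{Expanders}

Alon and Roichman \cite{AR} showed that $C\log n$ random elements give an
expander. The refinements in \cite{LR,LS,CM} still need $k\ge\frac12\log_2n$.
Theorem~E of \cite{HOT} allows a small multiple of $\log n$ for nilpotent groups,
with $d(G)$ replaced by the rank of the direct sum of the lower central
quotients. Boundedly many elements suffice for highly quasirandom groups
\cite{Sab}. Counting cocycles is a classical tool in the study of random
generation; see, for example, \cite{Lub}.

\subsection{Standing Hypothesis and Standard Tools}

Each of (i) and (ii) in Theorem~\ref{thm:A} implies the following, which is
assumed in \S\ref{sec:slow}--\S\ref{sec:far}.

\begin{hyp}
For every constant $C$, we have $e^{CM}\ll\min\{\log k,\ k-d\}$.
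\end{hyp}

We write $\sP$ for a quantity in $[1,e^{CM}]$, where the constant $C$ may change
from line to line and may depend on a fixed parameter $\eps$. Thus
$\sP\ll\sqrt{\log k}$, $\sP\ll k-d$ and $e^{\sP}=k^{o(1)}$. Note that $B=\sP$ and
$B!\le e^{\sP}$. When $k\gtrsim\log n$, every $\sP$ is bounded.

For a unitary representation $\rho$, put
$L_\rho:=\sum_i(1-\Re\rho(Z_i))$, where $\Re U:=\frac12(U+U^*)$. Then
$\langle L_\rho y,y\rangle=\frac12\sum_i\|\rho(Z_i)y-y\|^2$. Let $\Lambda_\rho$
be the least eigenvalue of $L_\rho$. We have $\E_Z\rho(S(sk))=e^{-s\cL_\rho}$,
where $\cL_\rho:=L_\rho$ for the undirected walk and
$\cL_\rho:=\sum_i(1-\rho(Z_i))$ for the directed one. In both cases
$\|e^{-s\cL_\rho}\|\le e^{-s\Lambda_\rho}$. With $\rho$ ranging over the
non-trivial irreducible representations, $\gamma=\min_\rho\Lambda_\rho/k$, and the
upper bound lemma \cite[Chapter~3B]{Dia} gives
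\begin{equation}\label{eq:ubl}
4\dtv(sk)^2\le\sum_{\rho}\dim\rho\,\|e^{-s\cL_\rho}\|_{\rm HS}^2
\le\sum_{\rho}(\dim\rho)^2e^{-2s\Lambda_\rho}.
\end{equation}
We also use the Ahlswede--Winter inequality \cite{AW}: for independent Hermitian
$N\times N$ matrices $Y_j$,
\begin{equation}\label{eq:aw}
\E\tr e^{\sum_jY_j}\le N\prod_j\|\E e^{Y_j}\|.
\end{equation}

\section{Slow Representations and Expansion}\label{sec:slow}

\subsection{Precise Statement}

Let $\Delta_*$ be the minimum of $k$ and of $\Delta(V)$ over the pairs with
$|V|\le B$. A cocycle is determined by its values on a generating set, so
$|\cD(V)|\le|V|^d$. Hence $\Delta_*\ge(k-d)\log2\gg\sP$.

For a pair with $|V|\le B$, let $O$ be the orbit of $\chi$ under the action
$(g\psi)(v):=\psi(g^{-1}v)$. Then $\varphi(v)$ is the average of $\psi(v)$ over
$\psi\in O$. If $v\ne0$, one of these at most $B$ terms is a non-trivial root of
unity of order at most $B$. Therefore
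\begin{equation}\label{eq:basic}
B^{-3}\le\lambda(V,\chi)\le2,\qquad
\Delta_*\ge ke^{-4\sigma},\qquad
\sigma\le B^3\log(k/\Delta_*).
\end{equation}

\begin{thm}\label{thm:upper}
Assume Hypothesis H and fix $\eps\in(0,\frac1{100}]$. There is a deterministic
$s_1=\sigma/(1-\eps)+\sP$ such that, whp,
\[
\sum_{\rho\ne1}(\dim\rho)^2e^{-2s_1\Lambda_\rho}\le e^{-\Delta_*/4}.
\]
In particular, $\dtv(s_1k)\to0$ in probability and
$\gamma\ge\Delta_*/(8s_1k)$ whp.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:C} given Theorem~\ref{thm:upper}]
Here $M\le\max\{1,1/\eps\}$. Since $d\le2\log n$, we have
$k-d\ge\eps k/(2+\eps)$. So Hypothesis H holds, and $k/\Delta_*$, $\sigma$ and
$s_1$ are all bounded in terms of the constant $\eps$ of Theorem~\ref{thm:C}.
\end{proof}

\subsection{Outline of Proof}

Put $\theta:=(\eps/(40B^3))^2$ and $c:=\theta/(1000B^2)$, so that $1/c=\sP$. Call
a non-trivial irreducible representation \emph{slow} if $\Lambda_\rho\le ck$.

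In \S\ref{sec:index} we show that a slow representation has a vector fixed by a
subgroup of index at most $B$ that contains nearly all the generators. In
\S\ref{sec:cocycle} we show that it then comes from a cocycle, with values in one
of very few modules. A first-moment computation in \S\ref{sec:first} finishes the
proof.

\subsection{Reduction to Subgroups of Small Index}\label{sec:index}

\begin{lem}\label{lem:large}
Put $\alpha:=e^{-15M}$ and $D:=e^{22M/\alpha}$. Whp, no irreducible
representation of dimension at least $D$ is slow.
\end{lem}

\begin{proof}
There are at most $n\le e^{Mk}$ irreducible representations, so it suffices to
show that one of dimension $N\ge D$ is slow with probability at most $2e^{-2Mk}$.
Let $\tau:=N^{-1}\tr$ and $m:=\lfloor k/4\rfloor\ge k/5$. Put
$X:=\frac1{2m}\sum_{i\le2m}\rho(Z_i)$ and $A:=X^*X$, so $0\le A\le1$.

We have $\tau(A)\le\frac1{2m}+U$, where $U$ is the average of
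$|\tau(\rho(Z_i^{-1}Z_j))|$ over distinct $i,j\le2m$. As in \cite{Hoe}, $U$ is an
average, over the perfect matchings of $[2m]$, of means of $m$ independent terms.
Orthogonality of characters gives $\E|\tau(\rho(Z_1))|\le1/N$, and
$N^x\le1+Nx$ on $[0,1]$. So Jensen's inequality gives $\E N^{mU}\le2^m$. Since
$1/m\le\alpha$,
\[
\PP(\tau(A)>\alpha)\le(2N^{-\alpha/2})^m\le e^{-2Mk}.
\]

Condition on $Z_1,\dots,Z_{2m}$ with $\tau(A)\le\alpha$. For $2m<j\le4m$, the
matrices $Y_j:=\rho(Z_j)^*A\rho(Z_j)$ are independent and lie between $0$ and
$1$. By Schur's lemma each has mean $\tau(A)$ times the identity. Hence
$\|\E\alpha^{-Y_j}\|\le2$, and \eqref{eq:aw} gives
\[
\PP\Bigl(\Bigl\|\sum_jY_j\Bigr\|\ge m\Bigr)\le N(4\alpha)^m\le e^{-2Mk},
\]
using $N\le\sqrt n$.

Suppose that $\rho$ is slow. Then some unit vector $y$ has
$\sum_i\|\rho(Z_i)y-y\|^2\le k/500$. The mean of $\|\rho(Z_i)y-y\|$ over any $2m$
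indices is therefore below $0.08$. So the mean of $\|X\rho(Z_j)y\|$ over
$2m<j\le4m$ exceeds $0.84$. Thus
$\sum_j\langle Y_jy,y\rangle\ge2m(0.84)^2>m$, and one of the two unlikely events
above has occurred.
\end{proof}

\begin{lem}\label{lem:small}
Whp, every slow representation has a non-zero vector fixed by a subgroup $R$ that
has index at most $B$ and contains all but at most $\theta k$ of the generators.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:large} we may assume $\dim\rho<D$. Put $\eta:=1/(4B)$. For each
such $\rho$, fix an $\eta/4$-net of the unit sphere, of size at most
$(1+32B)^{2D}=e^{o(k)}$. For $z$ in the net, let
$X_z:=\{g:\|\rho(g)z-z\|\le\eta\}$. If $|X_z|<n/B$, then $X_z$ contains half of
the generators with probability at most $2^kB^{-k/2}\le e^{-2Mk}$. So, whp, this
happens for no $\rho$ and no such $z$.

Let $\rho$ be slow, and let $y$ be a unit eigenvector for $\Lambda_\rho$. At most
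$8ck/\eta^2\le\theta k$ indices have $\|\rho(Z_i)y-y\|>\eta/2$. If $z$ is a net
point within $\eta/4$ of $y$, then all the other generators lie in $X_z$. Hence
$|X_z|\ge n/B$, and $R:=\langle X_z\rangle$ has index at most $B$.

The set $X_z$ is symmetric and contains the identity. Along a geodesic
$g_0,g_1,\dots$ in the Cayley graph of $R$ with respect to $X_z$, the sets
$g_{3j}X_z$ are disjoint. So each $g\in R$ is a product of at most $3B$ elements
of $X_z$, and $\|\rho(g)z-z\|\le3/4$. The average of $\rho(g)z$ over $R$ is the
required vector.
\end{proof}

\subsection{Reduction to Cocycles}\label{sec:cocycle}

There may be far too many subgroups of index at most $B$ for a union bound. The
next, deterministic, lemma sorts them into few classes. We write $K'$ for the
commutator subgroup of $K$.

\begin{lem}\label{lem:cover}
There is a family $\cK$ of at most $e^{\eps k}$ normal subgroups, each of index
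at most $e^{\sP}$, such that every subgroup of index at most $B$ contains $K'$ for
some $K\in\cK$.
\end{lem}

\begin{proof}
\emph{Step 1.} Let $\Gamma$ be a finite group and let $x,y$ be non-commuting
elements of a quotient $Q$ of $\Gamma$. Let $\mathcal E$ be the set of
irreducible representations $\psi$ of $\Gamma$ such that the image of $\ker\psi$
in $Q$ contains both $x$ and $y$. We claim that $\mathcal E$ has Plancherel
measure at most $\frac12$; this measure gives $\psi$ mass
$(\dim\psi)^2/|\Gamma|$.

Choose an irreducible representation $\pi$ of $Q$ with $\pi([x,y])\ne1$, and view
it as a representation of $\Gamma$. Suppose that $\psi,\psi'\in\mathcal E$ and
that $\psi'$ occurs in $\psi\otimes\pi$. Then $\pi$ occurs in
$\bar\psi\otimes\psi'$. Lift $x$ to $g\in\ker\psi$ and $y$ to $h\in\ker\psi'$.
The commutator $[g,h]$ lies in both kernels, hence in $\ker\pi$, which is a
contradiction.

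Let $W$ be the part of the regular representation whose constituents lie in
$\mathcal E$. We have shown that $W\otimes\pi$ has no constituent in
$\mathcal E$. It embeds in the tensor product of $\pi$ with the regular
representation, which is a sum of $\dim\pi$ regular representations. Hence
$\dim W\le|\Gamma|-\dim W$, as claimed.

\emph{Step 2.} Put $b:=B!$, $r:=\lceil\log_2(2b^2)\rceil$ and
$\ell:=\lceil4rM/\eps\rceil$. Let $\mathcal F$ be a non-empty set of normal
subgroups of index at most $b$. Given $N_1,\dots,N_\ell\in\mathcal F$, sample $r$
independent Plancherel representations of $\Gamma:=G/\bigcap_jN_j$. Let $K$ be
the intersection of their kernels in $G$. By Step 1, the image of $K$ in $G/N_j$
is non-Abelian with probability at most $b^22^{-r}\le\frac12$. So some outcome
$K$, of index at most $b^\ell$, has $K'\le N_j$ for at least half of the $j$.

At most $n^r$ subgroups are intersections of kernels of $r$ irreducible
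representations of $G$. Hence a single $K$ serves a proportion at least $n^{-r}$
of the tuples in $\mathcal F^\ell$. If $q$ is the proportion of $N\in\mathcal F$
with $K'\le N$, then $2^\ell q^{\ell/2}\ge n^{-r}$. Thus
$q\ge\frac14e^{-\eps k/2}$.

\emph{Step 3.} A subgroup of index at most $B$ contains the kernel of a
homomorphism to the symmetric group on $B$ points. There are at most
$b^{\log_2n}\le e^{\sP k}$ such kernels. Apply Step 2 repeatedly to those not yet
covered. The process stops after at most
$4e^{\eps k/2}\sP k+1\le e^{\eps k}$ rounds.
\end{proof}

Call a normal subgroup $K$ \emph{robust} if no proper subgroup of $G$ containing
$K$ contains more than $3k/4$ of the generators. A group of order at most
$e^{\sP}$ is generated by at most $\sP$ elements, as are its subgroups. So it has
at most $e^{\sP}$ subgroups, and at most $e^{\sP}$ modules of size at most $B$. By
Hoeffding's inequality,
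\begin{equation}\label{eq:robust}
\PP(K\text{ is not robust})\le e^{\sP-k/8}\qquad\text{if }[G:K]\le e^{\sP}.
\end{equation}

Let $(V,\chi)$ be a pair with orbit $O$, and let $f\in\cD(V)$. Define a unitary
representation on $\mathbb C^O$, and a unit vector, by
\[
\rho_f(g)e_\psi:=(g\psi)(f(g))\,e_{g\psi},\qquad
u:=|O|^{-1/2}\sum_{\psi\in O}e_\psi .
\]
Then
\begin{equation}\label{eq:coeff}
\langle\rho_f(g)u,u\rangle=\varphi(f(g)),\qquad
\langle\rho_f(g)u,e_\chi\rangle=|O|^{-1/2}\chi(f(g)).
\end{equation}
If $f(g)=0$, then $\rho_f(g)$ is the permutation matrix $\rho_0(g)$. The
\emph{weight} of $f$ is $w(f):=|\{i:f(Z_i)\ne0\}|$. Put $c_0:=1/(16B^3)$.

\begin{lem}\label{lem:orbit}
Let $(V,\chi)$ be a pair with $|V|\le B$ on which some robust subgroup acts
trivially. If $I\subseteq[k]$ and $|I|\ge7k/8$, then
$\sum_{i\in I}(1-\Re\rho_0(Z_i))\ge c_0k$ on $u^\perp$.
\end{lem}

\begin{proof}
It suffices to test real unit vectors $y\perp u$. The entries of $y$ have range
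at least $B^{-1/2}$. So there is a non-empty proper subset of $O$ on which every
entry exceeds every entry outside by at least $B^{-3/2}$. The stabiliser of this
subset is a proper subgroup containing the robust one. Hence at least $k/8$
indices in $I$ do not stabilise it, and each contributes at least
$\frac12B^{-3}$.
\end{proof}

\begin{prop}\label{prop:class}
Whp, every slow representation $\rho$ is isomorphic to $\rho_f$ for some pair
$(V,\chi)$ and some surjective $f\in\cD(V)$ such that
\[
|V|\le B,\qquad\Delta(V)\le k/2,\qquad
\Lambda_\rho\ge(1-\eps)\lambda(V,\chi)\,w(f).
\]
\end{prop}

\begin{proof}
By \eqref{eq:robust}, whp every $K\in\cK$ is robust. Let $\rho$ be slow. Take $R$
and an $R$-fixed vector $y\ne0$ from Lemma~\ref{lem:small}, and take $K\in\cK$
with $K'\le R$. Robustness gives $KR=G$.

\emph{The cocycle.} The subgroup $K\cap R$ is normalised by $R$, and also by $K$
since it contains $K'$. So it is normal in $G$. It fixes $y$, so it lies in
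$\ker\rho$. Thus $V:=K/(K\cap\ker\rho)$ is a module under conjugation, on which
$K$ acts trivially, and $|V|\le[G:R]\le B$. It is non-zero because $\rho$ is
non-trivial. For $g=xr$ with $x\in K$ and $r\in R$, let $f(g)$ be the image of
$x$ in $V$. This is a well-defined surjective cocycle. It vanishes on $R$, so
$w:=w(f)\le\theta k$.

Decompose $y=\sum_\psi y_\psi$ according to the characters $\psi$ of $V$. Then
$\rho(r)y_\psi=y_{r\psi}$ for $r\in R$. Hence
$\rho(g)y_\psi=(g\psi)(f(g))y_{g\psi}$ for all $g$. Choose $\chi$ with
$y_\chi\ne0$. By irreducibility, $(y_\psi)_{\psi\in O}$ is a basis, so
$\rho\cong\rho_f$. Since $V$ acts faithfully in $\rho$, the characters in $O$ have
no common kernel. So $(V,\chi)$ is a pair.

\emph{The eigenvalue.} Write $\lambda:=\lambda(V,\chi)$ and $L_\rho=L_0+L_1$,
where $L_0$ collects the indices with $f(Z_i)=0$. Then $L_0u=0$, and
$L_0\ge c_0k$ on $u^\perp$ by Lemma~\ref{lem:orbit}. Also $0\le L_1\le2w$, and
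$\langle L_1u,u\rangle\ge\lambda w$ by \eqref{eq:coeff}.

Let $au+z$ be a unit vector, with $z\perp u$. If $\|z\|^2\ge2w/(c_0k)$, then
$L_0$ alone contributes at least $2w\ge\lambda w$. Otherwise
$\|z\|^2\le32B^3\theta$. Using $|a|\ge1-\|z\|$ and $\lambda\ge B^{-3}$,
\[
\|L_1^{1/2}(au+z)\|\ge|a|\sqrt{\lambda w}-\sqrt{2w}\,\|z\|
\ge\sqrt{\lambda w}\,\bigl(1-3B^{3/2}\|z\|\bigr)
\ge\sqrt{\lambda w}\,(1-\eps/2).
\]

\emph{The module.} For a fixed surjective cocycle $f$, the affine action
$v\mapsto gv+f(g)$ is transitive. So the values $f(Z_i)$ are independent and
uniform on $V$. For a fixed module with $|V|\le B$, the expected number of
surjective cocycles of weight at most $\theta k$ is therefore at most
\[
e^{-\Delta(V)}\sum_{j\le\theta k}\binom kjB^j
\le e^{-\Delta(V)}(eB/\theta)^{\theta k}\le e^{-\Delta(V)+\eps k}.
\]
At most $e^{\eps k+\sP}$ such modules are acted on trivially by a member of
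$\cK$. Whp, none of those with $\Delta(V)>k/2$ has such a cocycle.
\end{proof}

\begin{lem}\label{lem:few}
There are at most $e^{\sP}$ modules with $|V|\le B$ and $\Delta(V)\le k/2$.
\end{lem}

\begin{proof}
Put $N_0:=G$. As long as possible, choose such a module $V_j$ on which $N_{j-1}$
acts non-trivially, and let $N_j$ be the kernel of that action. Then $N_j$ is
normal in $G$, of index at most $(B!)^j$. We show that the process stops within
$9M\log B$ steps. All the modules in question are then modules for one group of
order at most $e^{\sP}$, and the lemma follows.

Let $j\le9M\log B+1$, so that $[G:N_j]=k^{o(1)}$, and write $V:=V_j$. Each
$f\in\cD(V)$ is a homomorphism on $N_j$, and $f(gxg^{-1})=gf(x)$ for $x\in N_j$
and $g\in G$. So $f$ vanishes on $N_j'$, and $f(N_j)$ is a submodule.

Consider the restriction of cocycles to $N_{j-1}'$. Fix $g\in N_{j-1}$ acting
non-trivially on $V$. Let $U\ne V$ be the largest submodule fixed pointwise by
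$g$. If $f$ restricts to zero, then
\[
gf(x)-f(x)=f(gxg^{-1}x^{-1})=0\qquad\text{for }x\in N_j,
\]
so $f(N_j)\subseteq U$. Modulo $U$, such an $f$ is constant on the cosets of
$N_j$. Two cocycles that agree modulo $U$ differ by an element of $\cD(U)$. Hence
the kernel of restriction has size at most
$B^{[G:N_j]}|U|^d\le e^{o(k)}(|V|/2)^k$.

The image therefore has size at least $2^ke^{-k/2-o(k)}\ge e^{k/6}$. On the other
hand, a restriction vanishes on $N_j'$, so it is determined by its values at
$\log_2[N_{j-1}':N_j']$ or fewer fixed elements. Thus
$\log_2[N_{j-1}':N_j']\ge k/(6\log B)$. These logarithms sum to at most
$\log_2n\le\frac32Mk$, so $j\le9M\log B$.
\end{proof}

\subsection{Upper Bound on Mixing}\label{sec:first}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Put $s_1:=(\sigma+B^3\log(2B))/(1-\eps)+M/c$. The representations that are not
slow contribute at most $ne^{-2s_1ck}\le e^{-k}$.

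By Proposition~\ref{prop:class}, whp the slow ones contribute at most
$B^2\sum_{(V,\chi)}\sum_fx^{w(f)}$. Here $(V,\chi)$ ranges over the pairs with
$|V|\le B$ and $\Delta(V)\le k/2$, the cocycle $f$ is surjective, and
$x:=e^{-2s_1(1-\eps)\lambda(V,\chi)}$. The choice of $s_1$ gives
$Bkx\le\Delta(V)/2$. So, for each pair,
\[
\E\sum_fx^{w(f)}\le|\cD(V)|\Bigl(\frac{1+Bx}{|V|}\Bigr)^k
\le e^{-\Delta(V)+Bkx}\le e^{-\Delta_*/2}.
\]
There are at most $e^{\sP}$ pairs by Lemma~\ref{lem:few}, and $\sP\ll\Delta_*$.
Markov's inequality gives the stated bound. The consequences follow from
\eqref{eq:ubl} and by considering a single term of the sum.
\end{proof}

\section{TV Cutoff: Near the Generation Threshold}\label{sec:near}

\subsection{Precise Statement and Outline of Proof}

\begin{thm}\label{thm:near}
Assume Hypothesis H and that $\log\sigma\gg M$. Then there is cutoff whp at time
$\sigma k$.
\end{thm}

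Here $\sP\ll\sigma$, so Theorem~\ref{thm:upper} gives the upper bound. For the
lower bound we attach to the path a vector $\xi$ of $k$ characters of the optimal
module. A second-moment computation confines $\xi$ to a small set. We then show
that this confines $S$ to a small subset of $G$.

\subsection{Lower Bound on Total-Variation Mixing}

\begin{proof}[Proof of Theorem~\ref{thm:near}]
Let $(V,\chi)$ attain $\sigma$, and let $v\ne0$ attain
$\lambda:=\lambda(V,\chi)$. Write $\Delta:=\Delta(V)$. Fix $\eps\in(0,1)$ and put
$s:=(1-\eps)\sigma$, so $s\le B^3\log k=k^{o(1)}$. Since $\Delta\ge1$ and
$\lambda\sigma\to\infty$,
\begin{equation}\label{eq:A}
A:=ke^{-2\lambda s}=k^\eps\Delta^{1-\eps}=\Delta e^{2\eps\lambda\sigma}
\quad\text{satisfies}\quad A\ge k^\eps\quad\text{and}\quad A\gg\Delta.
\end{equation}
Let $K$ be the kernel of the action on $V$. Its index is at most $B!$, so it is
robust whp. Fix generators $Z$ for which it is robust.

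The free group on $x_1,\dots,x_k$ acts on $V$ through $x_i\mapsto Z_i$. For
$y\in V^k$, let $f_y$ be its unique cocycle with $f_y(x_i)=y_i$. Let $\mathsf w$
be the word spelled by the walk up to time $sk$. The map
$\xi:y\mapsto\chi(f_y(\mathsf w))$ is a character of $V^k$, say
$\xi(y)=\prod_i\xi_i(y_i)$. Define
\[
\Omega:=\Bigl\{\zeta\in\widehat V^k:
\Bigl|\sum_i\zeta_i(v)\Bigr|^2\ge kA/4\Bigr\}.
\]
For uniform $\zeta$, the $\zeta_i(v)$ are independent, centred and of modulus
one. Hoeffding's inequality gives $|\Omega|\le4e^{-A/16}|V|^k$.

\emph{Step 1: $\PP_Z(\xi\in\Omega)\to1$.} Let $y$ have at most two non-zero
coordinates. Define the representation $\rho_{f_y}$ of the free group as in
\S\ref{sec:cocycle}, and let $\cL$ be the associated operator, with $x_i$ in
place of $Z_i$. By \eqref{eq:coeff},
$\E_Z\xi(y)=|O|^{1/2}\langle e^{-s\cL}u,e_\chi\rangle$.

Split $\cL=\cL_0+\cL_1$, where $\cL_0$ collects the indices with $y_i=0$. Then
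$\|\cL_1\|\le4$. The operator $\cL_0$ kills $u$ and preserves $u^\perp$, where
$\Re\cL_0\ge c_0k$ by Lemma~\ref{lem:orbit}. Write
$e^{-r\cL}u=a(r)u+z(r)$ with $z(r)\perp u$; this vector has norm at most $1$.
With $\Pi$ the projection onto $u^\perp$ and $\mu:=\langle\cL_1u,u\rangle$,
\[
z'=-\cL_0z-\Pi\cL_1e^{-r\cL}u,\qquad a'=-\mu a-\langle\cL_1z,u\rangle.
\]
The first equation gives $\|z(r)\|\le4/(c_0k)$. As $\Re\mu\ge0$, the second gives
$|a(s)-e^{-s\mu}|\le16s/(c_0k)$. Hence, uniformly in $y$,
\[
|\E_Z\xi(y)-e^{-s\mu}|\le k^{-1+o(1)}.
\]

If $y$ has the single non-zero coordinate $v$, then $\mu$ equals $1-\varphi(v)$
for the directed walk and $\lambda$ for the undirected one. In both cases its
real part is $\lambda$. If the non-zero coordinates are $v$ and $-v$, then
$\mu=2\lambda$. So $Y:=\sum_i\xi_i(v)$ satisfies
\[
|\E_ZY|^2\ge kA-k^{1+o(1)},\qquad\E_Z|Y|^2\le kA+k^{1+o(1)}.
\]
Chebyshev's inequality and \eqref{eq:A} prove the claim.

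\emph{Step 2: the walk lies in a small set.} For $g\in G$, let $\Theta(g)$ be the
character $f\mapsto\chi(f(g))$ of $\cD(V)$. For $x\in K$ we have
$\Theta(xg)=\Theta(x)\Theta(g)$. So $\Theta(K)$ is a group, and each fibre of
$\Theta$ has density at most $1/|\Theta(K)|$ in $G$.

If $f$ is annihilated by $\Theta(K)$, then the submodule $f(K)$ lies in
$\ker\chi$, so it is zero. Such an $f$ is constant on the cosets of $K$, so there
are at most $B^{B!}$ of them. Hence $|\Theta(K)|\ge|\cD(V)|B^{-B!}$.

Finally, $\Theta(S(sk))(f)=\xi(f(Z_1),\dots,f(Z_k))$, so $\xi$ determines
$\Theta(S(sk))$. On the event $\{\xi\in\Omega\}$, the walk therefore lies in a
set, depending only on $Z$, of density at most
\[
B^{B!}\,|\Omega|/|\cD(V)|\le4\exp\bigl(k^{o(1)}+\Delta-A/16\bigr).
\]
This tends to $0$ by \eqref{eq:A}. So $\dtv(sk)\to1$ in probability.
\end{proof}

\section{TV Cutoff: Away from the Generation Threshold}\label{sec:far}

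\subsection{Precise Statement}

\begin{thm}\label{thm:far}
Assume Hypothesis H, $k\lesssim\log n$ and $\sigma\le\sqrt{\log k}$. Take $s_1$
from Theorem~\ref{thm:upper} with $\eps=\frac1{100}$. There is a deterministic
$t_*$ with $k/\log k\lesssim t_*\le s_1k$ such that, in probability,
\[
\dtv(t_*)\to1\qquad\text{and}\qquad\dtv(t_*+k^{3/4})\to0.
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:A} given Theorem~\ref{thm:far}]
Apply Theorem~\ref{thm:far} to the terms of the sequence with
$\sigma\le\sqrt{\log k}$. The other terms have $\log\sigma\gg M$, so
Theorem~\ref{thm:near} applies to them.

For the last assertion $M$ is bounded, so it suffices to show that
$\sigma\to\infty$. If $\sigma$ were bounded along a subsequence, then
Theorem~\ref{thm:upper} and \eqref{eq:basic} would give $\gamma\ge c'$ whp, for a
constant $c'>0$. Deleting $\lfloor c'k/4\rfloor$ generators lowers each
$\Lambda_\rho$ by at most $c'k/2$. The remaining ones would still generate $G$,
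contradicting $k-d\ll k$.
\end{proof}

\subsection{Concentration of Information}

Put $J_t:=-\log p_t(S(t))$. The following variance is taken over both the
generators and the path.

\begin{prop}\label{prop:var}
If $\sqrt k\le t\le3k\sqrt{\log k}$, then $\Var J_t\le3k^{1.06}$ for large $k$.
\end{prop}

\begin{proof}
\emph{Coordinates.} Let $\omega_i$ record the rings of clock $i$ in $[0,t]$, with
their signs. Call $i$ \emph{single} if it rings exactly once. Following Zhu
\cite{Zhu}, let $X_i$ be the position of the walk just after that ring if $i$ is
single, and let $X_i:=Z_i$ otherwise. Given $\omega=(\omega_i)$, one recovers $Z$
from $X$ by treating the single indices in chronological order. So $Z\mapsto X$
is a bijection of $G^k$, and the pairs $(X_i,\omega_i)$ are independent and
identically distributed.

Let primes denote the configuration in which $(X_1,\omega_1)$ is resampled. By
the Efron--Stein inequality \cite{ES} and symmetry,
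$\Var J_t\le\frac k2\E(J_t-J_t')^2$.

\emph{Pinnings.} Put $\ell:=k^{1/100}$ and $L:=\ell^3$. Divide $[0,t]$ into
\emph{cells} with lengths in $[\ell,2\ell]$. A \emph{pinning} consists of a set
$\cW$ of at most $4\ell$ cells, a possible word of length at most $4\ell$ for
each of them, and a set $I$ of at most $17\ell^2$ indices. Its event $E$ is that
the walk spells the given words in these cells and that no index of $I$ rings
outside them.

There are at most $e^{O(\ell^2\log k)}\le e^{L/2}$ pinnings, and each has
$\PP(E)\ge e^{-O(\ell^2\log k)}\ge e^{-L}$. Let $q_E(g):=\PP_Z(S(t)=g\mid E)$.
Then $q_E\le e^Lp_t$. Also, the probability that $E$ occurs and
$q_E(S(t))<e^{-L}p_t(S(t))$ is at most $e^{-L}$.

Call a configuration \emph{good} if the following hold.
\begin{enumerate}
\item[(a)] Clock $1$ rings at most $\ell$ times. Each cell contains at most
$4\ell$ rings, including the ring of some single index $j\ne1$.
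\item[(b)] Every pinning whose event $E$ occurs has $|J_t+\log q_E(S(t))|\le L$.
\end{enumerate}
The indices are independently single with their ring in a given cell, each with
probability at least $(\ell/k)e^{-t/k}=\ell k^{-1-o(1)}$. Together with Poisson
tail bounds and the preceding paragraph, this shows that a configuration is good
except with probability $O(k^{-100})$.

\emph{Comparison.} Suppose that both configurations are good. Let $\cW$ consist
of the cells that meet $\omega_1\cup\omega_1'$ and their immediate successors.
Let $I$ consist of $1$ and the single indices $j\ne1$ that ring in $\cW$. The
words spelled in $\cW$ by the two configurations define two pinnings. Their
events $E$ and $E'$ hold for $\omega$ and $\omega'$ respectively.

Just after the ring of a single $j\ne1$, both walks are at $X_j$. From such a
ring, or from time $0$, they agree until the next point of
$\omega_1\cup\omega_1'$. By (a), they therefore agree on the closure of every
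cell outside $\cW$. This has two consequences. First, $Z_j=Z_j'$ for all
$j\notin I$. Second, the walks have equal increments over each maximal run of
cells of $\cW$, except possibly a run that ends at time $t$.

Given $E$, the endpoint of the walk is a product of these fixed increments and of
independent walks that use only the generators outside $I$. The same is true
given $E'$, with generators $Z'$. So the two conditional laws differ only by the
right translation coming from a final run, and $S(t)$ and $S'(t)$ differ by the
same translation. Hence $q_E(S(t))=q'_{E'}(S'(t))$, and (b) gives
$|J_t-J_t'|\le2L$.

Finally, $J_t\ge0$ and $\PP(J_t>\log n+x)\le e^{-x}$, so $\E J_t^4=O(k^5)$. By
Cauchy--Schwarz, the configurations that are not good contribute $o(1)$ to
$\E(J_t-J_t')^2$. Thus $\Var J_t\le\frac k2(4L^2+o(1))$.
\end{proof}

\subsection{Lower and Upper Bounds on Total-Variation Mixing}

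\begin{proof}[Proof of Theorem~\ref{thm:far}]
We have $1\le s_1\le3\sqrt{\log k}$. By Theorem~\ref{thm:upper} and
\eqref{eq:basic}, whp $\gamma\ge k^{-o(1)}$.

The expected entropy $h(t):=\E J_t$ is continuous, with $h(0)=0$. Since
$\PP_Z(p_t(S(t))>2/n)\le2\dtv(t)$, we have $J_{s_1k}\ge\log n-1$ whp.
Proposition~\ref{prop:var} then gives $h(s_1k)\ge\log n-k^{0.6}$. So there is a
$t_*\le s_1k$ with $h(t_*)=\log n-k^{2/3}$. The entropy of the word spelled by
the walk bounds $h$, giving $h(t)\le t\log(2k)+t+1$. Hence $t_*\gtrsim k/\log k$.

By Proposition~\ref{prop:var}, whp
\[
e^{k^{2/3}/2}\le n\,p_{t_*}(S(t_*))\le e^{2k^{2/3}}.
\]
The elements satisfying the lower bound form a set of density $o(1)$, so
$\dtv(t_*)\to1$. By the upper bound, whp $p_{t_*}$ is within $o(1)$ in TV of a law
whose density has $L_2$ norm at most $2e^{k^{2/3}}$. After a further time
$k^{3/4}$, that law is within $2e^{k^{2/3}-\gamma k^{3/4}}=o(1)$ of uniform.
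\end{proof}

\section{Wilson's Conjecture}\label{sec:wilson}

\subsection{Precise Statement and Outline of Proof}

The key estimate says that, while the walk is far from uniform, each generator
supplies at least as much entropy as a coordinate of the hypercube. It does not
require Hypothesis H. Write $\Ent$ for Shannon entropy.

\begin{prop}\label{prop:entropy}
If $s_*\lesssim1$ and $\E\dtv(s_*k)\to1$, then
$\E\Ent(p_{s_*k})\ge k\,(H_2(s_*)-o(1))$.
\end{prop}

To see the idea, suppose that the other generators span a subgroup not containing
$Z_1$. The probability $a$ of lying in that subgroup falls at least as fast as it
does on $\Z_2$, and its fall produces entropy. In general there is no such
subgroup. We replace its indicator by a small power of the conditional
probability, given the position, that $Z_1$ has not been used.

\subsection{Entropy Produced by One Generator}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
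Notation in this proof is local. For $0<s\le s_*$, write $S$ and $p$ for $S(sk)$
and $p_{sk}$. Let $X:=Z_1$ for the directed walk, and $X:=Z_1^{\pm1}$ with an
independent fair sign for the undirected one. Differentiating the entropy and
using the symmetry between the generators,
\[
\E\Ent(p_{s_*k})=k\int_0^{s_*}F(s)\,ds,\qquad
F(s):=\E\sum_{x\in\langle Z\rangle}p(x)\log\frac{p(x)}{p(xX)}.
\]
Let $q(x):=\PP_Z(S=x\text{ and clock $1$ has not rung})$. Then $q\le p$, and $q$
is independent of $X$. Fix $\beta\in(0,1)$. Put $\phi:=(q/p)^\beta$, with
$\phi=0$ where $q=0$, and set
\[
a(s):=\E\phi(S),\qquad b(s):=\E\phi(SX).
\]
The function $a$ is smooth for $s>0$ and tends to $1$ as $s\to0$.

\emph{Step 1: evolution of $a$.} We have $a=\E\sum_x\Psi(p(x),q(x))$, where
$\Psi(p,q):=p^{1-\beta}q^\beta$ is concave and $x$ ranges over
$\langle Z_2,\dots,Z_k\rangle$. A step by $z=Z_i^{\pm1}$ with $i\ne1$ acts in the
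same way on $p$ and $q$. By concavity its contribution to $a'$ is at least its
rate times
\[
\sum_x\bigl[\Psi(p(xz^{-1}),q(xz^{-1}))-\Psi(p(x),q(x))\bigr]=0.
\]
Clock $1$ moves $p$ and kills $q$, both at rate $1$. It contributes
$(1-\beta)(b-a)-\beta a$. Hence
\begin{equation}\label{eq:evol}
a'\ge b-a-\beta.
\end{equation}

\emph{Step 2: near-disjointness.} Put $\kappa:=(1-\E\dtv(s_*k))^{-1/2}\to\infty$
and $\delta:=\beta^{1/\beta}$. Thus $\phi\ge\beta$ implies $q\ge\delta p$. The
set $U:=\{x:q(x)\ge\kappa/n\}$ has size at most $n/\kappa$ and is independent of
$X$. So
\[
\PP\bigl(\phi(S)\ge\beta,\ SX^{\pm1}\in U\bigr)
\le\delta^{-1}\,\E\sum_xq(x)\mathbf 1(xX^{\pm1}\in U)\le\frac1{\delta\kappa}.
\]
Also $\sum_x\min\{p(x),1/n\}=1-\dtv(sk)\le1-\dtv(s_*k)$. So
\[
\PP\bigl(\phi(S)\ge\beta,\ S\notin U\bigr)
\le\PP\Bigl(p(S)<\frac\kappa{\delta n}\Bigr)
\le\frac\kappa\delta\cdot\kappa^{-2}=\frac1{\delta\kappa}.
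\]
Put $\tilde\phi:=\phi\mathbf 1_U$, $\tilde a:=\E\tilde\phi(S)$ and
$\tilde b_\pm:=\E\tilde\phi(SX^{\pm1})$. With $\eta:=\beta+1/(\delta\kappa)$,
these two estimates and $0\le\phi\le1$ give
\begin{equation}\label{eq:disj}
\tilde a\ge a-\eta,\qquad\tilde b_+\le b,\qquad\tilde b_\pm\le1-a+\eta.
\end{equation}

\emph{Step 3: a lower bound on $F$.} We use the Donsker--Varadhan-type inequality
$y\log(y/z)\ge yg+y-ze^g$, valid for $y,z>0$ and real $g$. For $\theta\ge0$, take
$y=p(x)$, $z=p(xX)$ and $g=\theta(\tilde\phi(x)-\tilde\phi(xX))$. Convexity of
the exponential, applied to each of the two factors of $e^g$, gives
\[
e^g\le1+(e^\theta-1)\tilde\phi(x)-(1-e^{-\theta})\tilde\phi(xX).
\]
Summing over $x$ and taking expectations,
\[
F\ge\theta(\tilde a-\tilde b_+)-(e^\theta-1)\tilde b_-+(1-e^{-\theta})\tilde a.
\]
Fix $R>0$ and define the non-decreasing function
$\vartheta(x):=\min\{R,\max\{0,\log\frac x{1-x}\}\}$. For $\theta=\vartheta(a)$
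we have $(1-e^{-\theta})a\ge(e^\theta-1)(1-a)$. By \eqref{eq:evol} and
\eqref{eq:disj}, $\tilde a-\tilde b_+\ge\max\{-a',2a-1\}-2\eta$. Therefore
\begin{equation}\label{eq:F}
F\ge\vartheta(a)\max\{-a',\,2a-1\}-3e^R\eta.
\end{equation}

\emph{Step 4: integration.} Let $a_0(s):=\frac12(1+e^{-2s})$, so
$-a_0'=2a_0-1\ge0$. Put $m:=\min\{a,a_0\}$ and $\Phi(x):=\int_x^1\vartheta$. For
almost every $s$, either $(m,m')=(a,a')$, or $(m,m')=(a_0,a_0')$ and $a_0\le a$.
In both cases \eqref{eq:F} gives
$\frac d{ds}\Phi(m)=-\vartheta(m)m'\le F+3e^R\eta$. Hence
\[
\int_0^{s_*}F\ge\Phi(m(s_*))-3e^R\eta s_*\ge\Phi(a_0(s_*))-3e^R\eta s_*.
\]
As $R\to\infty$, $\Phi$ converges uniformly on $[\frac12,1]$ to the binary
entropy. Take the limit along the sequence, then let $\beta\to0$, and then let
$R\to\infty$.
\end{proof}

\subsection{Upper Bound on Total-Variation Mixing}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
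Write $T:=T(k,n)$ and $r:=k-\log_2n$. By passing to subsequences, we may assume
that one of three cases holds.

\emph{Case $k\gg\log n$.} Since $H_2(s)\sim s\log(1/s)$ as $s\to0$, we have
$T\sim\log n/\log(k/\log n)$. Every group is mixed whp at $1+\eps$ times this
time, by \cite{DH,R}; see \cite[\S7.2]{HOT} for a proof covering both walks.

\emph{Case $r\ll k$.} Since $\log2-H_2(s)\sim\frac12e^{-4s}$ as $s\to\infty$, we
have $T\to\infty$ on the scale $k$ and $ke^{-4T/k}\asymp r$. So
$s:=(1+\eps)T/k$ satisfies $ke^{-4s}\ll r$.

Every square matrix $A$ has $\|e^A\|_{\rm HS}^2\le\tr e^{A+A^*}$
\cite[Theorem~IX.3.1]{Bha}. For non-trivial irreducible $\rho$, the matrix
$\Re\rho(Z_1)$ has mean zero and spectrum in $[-1,1]$. By convexity,
$\|\E e^{-2s(1-\Re\rho(Z_1))}\|\le\frac12(1+e^{-4s})$. Now \eqref{eq:ubl} and
\eqref{eq:aw} give
\[
4\,\E\dtv(sk)^2\le n\Bigl(\frac{1+e^{-4s}}2\Bigr)^k
\le\exp(-r\log2+ke^{-4s})\to0.
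\]

\emph{Case $r\asymp k\asymp\log n$.} Here $k-d\ge r$, so Hypothesis H holds, and
$\sigma$ and $s_1$ are bounded. Theorem~\ref{thm:far} gives $t_*\lesssim k$ with
$\E\dtv(t_*)\to1$. Entropy is at most $\log n$, so
Proposition~\ref{prop:entropy} gives
\[
H_2(t_*/k)\le k^{-1}\log n+o(1).
\]
The ratio $k^{-1}\log n$ stays in a compact subset of $(0,\log2)$. Hence
$T\asymp k$ and $t_*\le(1+o(1))T$. By Theorem~\ref{thm:far}, the walk is mixed
whp at time $t_*+k^{3/4}\le(1+\eps)T$.
\end{proof}

\section{Concluding Remarks and Open Questions}

\subsection{Optimality of the Range}

\begin{prop}\label{prop:sharp}
Let $G:=(\Z_3^r\rtimes\Z_2)^m$, where $\Z_2$ acts by negation and $1\ll m\le r$.
Let $k:=r+\lfloor\frac12\log_3m\rfloor$. Then $k-d(G)\gg1$ and
$k\ge\log|G|/(2m)$, but $G_k$ is disconnected whp.
\end{prop}

Since $m$ may diverge arbitrarily slowly, the condition $k\asymp\log|G|$ in
Theorem~\ref{thm:A}(i) cannot be relaxed.

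\begin{proof}
Choose $g_1,\dots,g_{r+1}\in G$ so that, in the $j$th factor, $g_j$ is an
involution and the other $r$ elements form a basis of $\Z_3^r$. For $j\le m$, the
element $g_j^3$ is an involution supported in factor $j$. Its commutators with
the other $g_i$ generate the subgroup $\Z_3^r$ of that factor. So $d(G)\le r+1$.

In each factor, the $\Z_3^r$-components of the generators are $k$ independent
uniform vectors. They fail to span with probability
$1-\prod_{i=0}^{r-1}(1-3^{i-k})\ge3^{r-1-k}\ge\frac13m^{-1/2}$. In that case the
generators do not generate the factor. The $m$ factors are independent, so this
happens in some factor whp.
\end{proof}

\subsection{Open Questions}\label{sec:open}

Proposition~\ref{prop:sharp} shows that, for smaller $k$, a hypothesis stronger
than $k-d(G)\gg1$ is needed. Connectivity is the natural candidate.

\begin{question}
Suppose that $1\ll k\ll\log|G|$ and that $G_k$ is connected whp. Does the walk
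have cutoff whp?
\end{question}

Theorem~\ref{thm:A}(ii) answers this only for
$k\gg\log|G|/\log\log\log|G|$ and $k-d(G)\ge\log k$. Our method does not reach
smaller orders of $k$. Proposition~\ref{prop:var} relies on generators that are
used exactly once, and these disappear at times of order $k\log k$. The mixing
time of a cyclic group has order $k|G|^{2/k}$ \cite[Theorem~A]{HOT}, which
exceeds $k\log k$ as soon as $k\ll\log|G|/\log\log\log|G|$.

\end{document}
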